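\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}
\title[Sharp global well-posedness without symmetry]{Sharp global well-posedness for the intercritical wave equation without symmetry, and polynomial bounds for radial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing wave equation in dimensions $d\ge4$ with large data in the critical Sobolev space. When $\frac34<s_c<1$ we prove global well-posedness with no symmetry assumption, using a new interaction Morawetz estimate. For radial data we prove scattering with a polynomial bound, in the whole intercritical range and in a range below the conformal exponent.
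\end{abstract}
\maketitle

\section{Introduction}
This paper concerns real valued solutions of
\begin{equation}\label{nlw}
\Box u+F(u)=0,\qquad F(u)=|u|^{p-1}u,\qquad \vec u(0)=(u_0,u_1),\qquad u:\R\times\R^d\to\R,
\end{equation}
where $d\ge4$, $\Box=\partial_t^2-\Delta$ and $\vec u=(u,u_t)$. Set
\[
\cH^s=\dot H^s\times\dot H^{s-1},\qquad s_c=\frac d2-\frac2{p-1},\qquad q=\frac{(d+1)(p-1)}2 .
\]
The symmetry
\begin{equation}\label{scal}
u(t,x)\mapsto\lambda^{\frac2{p-1}}u(\lambda t,\lambda x)
\end{equation}
preserves the $\cH^{s_c}$ norm of the data and the $L^q_{t,x}$ norm of the solution. The regularity $s_c$ cannot be lowered, see \cite{LS,CCT}. When $s_c<1$, the energy
\[
E(u)=\int\frac12u_t^2+\frac12|\nabla u|^2+\frac{|u|^{p+1}}{p+1}\,dx
\]
is in general infinite for data in $\cH^{s_c}$.

Dodson \cite{D23b} proved that if $\frac12<s_c<1$, then \emph{radial} data in $\cH^{s_c}$ give global, scattering solutions, and that $\|u\|_{L^q_{t,x}}$ is bounded by an unspecified function of the norm of the data. Our first result removes the symmetry from the global well-posedness statement in the upper half of this range. Here $S(t)$ is the free evolution on pairs and $P_{>N}$ is a Littlewood--Paley projection.

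\begin{theorem}\label{t1}
Let $d\ge4$ and $\frac34<s_c<1$. Then \eqref{nlw} is globally well-posed for all data in $\cH^{s_c}$. Each solution satisfies
\[
\sup_{t\in\R}\|\vec u(t)\|_{\cH^{s_c}+\cH^1}<\infty,\qquad
\sup_{T>0}\,(1+T)^{-1/q}\|u\|_{L^q_{t,x}([-T,T]\times\R^d)}<\infty .
\]
Moreover, there are $\vec u_\pm\in\cH^{s_c}+\cH^1$ such that for every $N>0$,
\begin{equation}\label{hiscat}
\lim_{t\to\pm\infty}\|P_{>N}(\vec u(t)-S(t)\vec u_\pm)\|_{\cH^{s_c}}=0 .
\end{equation}
\end{theorem}

Our second result contains the main theorem of \cite{D23b}. It makes the bound polynomial and enlarges the range of $p$, since $\sqrt{(d+6)/(d-2)}$ is less than the conformal exponent $\frac{d+3}{d-1}$.

\begin{theorem}\label{t2}
Let $d\ge4$ and $\sqrt{\frac{d+6}{d-2}}<p<\frac{d+2}{d-2}$. Then \eqref{nlw} is globally well-posed and scattering for radial data in $\cH^{s_c}$. If $A=\|\vec u(0)\|_{\cH^{s_c}}$, then
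\begin{equation}\label{poly}
\|u\|_{L^q_{t,x}(\R\times\R^d)}+\sup_{t\in\R}\|\vec u(t)\|_{\cH^{s_c}}\le C(d,p)\,(A+A^{\Theta}),\qquad \Theta=\frac{(p+1)^2}{2(3-p)} .
\end{equation}
\end{theorem}

\begin{definition}
A solution on an interval $I$ is a function with $\vec u\in C(I;\cH^{s_c})$ that obeys Duhamel's formula and lies in $L^q_{t,x}(J\times\R^d)$ for compact $J\subset I$. When $s_c\le\frac12$ we also require it to lie in the space $Z_{2p}(J)$ of Section \ref{srad}. Global well-posedness means existence on $\R$, uniqueness, and continuous dependence on compact time intervals. A solution scatters if $S(-t)\vec u(t)$ converges in $\cH^{s_c}$ as $t\to\pm\infty$.
\end{definition}

\begin{remark}
It is conjectured that all data in $\cH^{s_c}$ scatter when $\frac12\le s_c<1$. Theorem \ref{t1} falls short of this in two ways. It does not cover $s_c\le\frac34$. Also, \eqref{hiscat} does not exclude a transfer of energy to frequency zero as $t\to\pm\infty$, so we obtain neither scattering in $\cH^{s_c}$ nor a global $L^q_{t,x}$ bound for nonradial data.
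\end{remark}

\subsection{Outline of previous results}
Local well-posedness in $\cH^{s_c}$ is due to Lindblad and Sogge \cite{LS}. For large radial data in the critical space, Dodson proved global well-posedness in three dimensions \cite{D18a,D18b}, and global well-posedness and scattering for the conformal and intercritical equations in higher dimensions \cite{D23a,D23b}. He obtained polynomial bounds for radial data in a smaller, $L^1$ based Besov space \cite{D22,D23b}. Lin \cite{Lin} and Xu \cite{Xu} recently treated critical radial data outside a ball in $\R^3$.

Without symmetry, the large data results known to us need an additional hypothesis. The Fourier truncation method of Bourgain \cite{B} and the I-method give global solutions for data that are smoother than critical, see \cite{KPV,GP,Sh12}, and \cite{MZF} for the Klein--Gordon equation in higher dimensions. Dodson, Lawrie, Mendelson and Murphy \cite{DLMM} proved scattering for $d=3$ assuming that the critical norm stays bounded. Yang \cite{Y} proved scattering for data in weighted energy spaces, including some subconformal powers. To our knowledge, Theorem \ref{t1} is the first unconditional global result for all data in $\cH^{s_c}$ with $s_c<1$.

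\subsection{Outline of the argument}
For Theorem \ref{t2} we subtract the free wave from $u$, as Dodson does for Besov data. In place of the conformal energy we use the multiplier $r^\kappa(\partial_t+\partial_r)$ of Dafermos and Rodnianski \cite{DR}, which Yang \cite{Y} applied to \eqref{nlw}; see also Shen \cite{Sh18}. The choice $\kappa=2(1-s_c)$ makes the estimate scale invariant, and the error term is then sublinear. No compactness argument is needed.

For Theorem \ref{t1} we show, in the manner of the I-method \cite{CKSTT}, that the energy of a mollification $v$ of $u$ is almost conserved for all time. The main new tool is an interaction Morawetz estimate. For a smooth solution with compactly supported data it reads
\begin{equation}\label{imintro}
\iiiint\frac{|u(t',y)|^{p+1}\,|\nabla_{t,x}u(t,x)|^2}{|x-y|^2}\,dy\,dt'\,dx\,dt\lesssim E(u)^2 .
\end{equation}
It is inspired by the interaction estimates for the Schr\"odinger equation \cite{CKSTT,PV} and by Serre's work on positive divergence free tensors \cite{Se}. Su and Zhao \cite{SZ} recently used an interaction identity to reach almost critical regularity for the cubic Schr\"odinger equation, and suggested adapting such identities to waves. The stress tensor of the wave equation is not positive, as noted in \cite{Se}. We get around this by integrating it in time before forming the interaction.

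Let $V=|v|^{p-1}$ and $W=|x|^{-2}*\int|v|^{p+1}dt$. Where $V\le W$, the estimate \eqref{imintro} controls $V|\nabla_{t,x}v|^2$. Where $V\ge W$, we show that $V$ is a small perturbation of $\Box$, globally in time. This uses the energy flux through light cones and a weighted extension estimate of Carbery, Iliopoulou and Wang \cite{CIW}.

Section \ref{spre} collects known results, and Section \ref{srad} proves Theorem \ref{t2}. Sections \ref{smor} and \ref{swt} contain the two estimates just described. Section \ref{sgwp} proves Theorem \ref{t1}.

\section{Strichartz estimates and local results}\label{spre}
Implicit constants depend on $d$ and $p$. Write $\partial=\nabla_{t,x}$, $\sigma=1-s_c$ and $q_0=\frac{2(d+1)}{d-1}$. Then
\begin{equation}\label{exps}
\frac4{p-1}=d-2+2\sigma,\qquad \frac{2(p+1)}{p-1}=d+2\sigma,\qquad \frac{p-1}q+\frac1{q_0}=\frac1{q_0'} .
\end{equation}
If $s_c>\frac12$, then $q_0<p+1<q$. A free wave is a solution of $\Box\psi=0$. The Strichartz estimates give, for free waves,
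\begin{equation}\label{str}
\|\psi\|_{L^{q_0}_{t,x}}\lesssim\|\vec\psi(0)\|_{\cH^{1/2}},\qquad\|\psi\|_{L^q_{t,x}}\lesssim\|\vec\psi(0)\|_{\cH^{s_c}}\quad(s_c\ge\tfrac12).
\end{equation}

\begin{theorem}[Local theory; \cite{LS}, see also \cite{D23b}]\label{tloc}
If $\frac12<s_c<1$, then \eqref{nlw} is locally well-posed in $\cH^{s_c}$, with unit speed of propagation. If the maximal time of existence $T_+$ is finite, then $\|u\|_{L^q_{t,x}([0,T_+)\times\R^d)}=\infty$.
\end{theorem}

For $\vec\psi\in C(I;\cH^{1/2})$, define the $2$-variation norm
\[
\|\psi\|_\cV^2=\sup_{t\in I}\|\vec\psi(t)\|_{\cH^{1/2}}^2+\sup_{t_0<\dots<t_n}\sum_k\|S(-t_{k+1})\vec\psi(t_{k+1})-S(-t_k)\vec\psi(t_k)\|_{\cH^{1/2}}^2 .
\]

\begin{lemma}\label{ltrans}
Let $a(t,x)$ be a real function and $m(D)$ a Fourier multiplier in $x$. Suppose that $2\le r<\infty$ and that $\|a\,m(D)\psi\|_{L^r_{t,x}}\le\kappa\|\vec\psi(0)\|_{\cH^{1/2}}$ for all free waves.

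(a) If $r>2$, then $\|a\,m(D)\psi\|_{L^r_{t,x}}+\|a\,m(D)|\nabla|^{-1}\psi_t\|_{L^r_{t,x}}\lesssim_r\kappa\|\psi\|_\cV$ for all $\psi$.

(b) If $\Box\psi=m(D)^*(ag)$ with zero data, then $\|\psi\|_\cV\lesssim\kappa\|g\|_{L^{r'}_{t,x}}$.
\end{lemma}
\begin{proof}
If $\psi$ is a free wave, then so is $|\nabla|^{-1}\psi_t$, with the same norm. Thus (a) holds for $U^r$ atoms, and follows from the embedding $V^2\subset U^r$ for $r>2$ \cite{KT,HHK}. For (b), apply the dual of the hypothesis on each $[t_k,t_{k+1}]$, square, and sum using $r'\le2$.
\end{proof}

\begin{theorem}[{\cite[Theorem 1.2]{CIW}}]\label{tciw}
For $\epsilon>0$, $R\ge1$, any ball $B_R\subset\R^d$ of radius $R$, and any weight $\mathsf w\ge0$,
\[
\int_{B_R}\Big|\int_{S^{d-1}}e^{ix\cdot\omega}g(\omega)\,d\omega\Big|^2\mathsf w(x)\,dx\lesssim_\epsilon R^\epsilon\sup_{\mathcal T}\Big(\int_{\mathcal T}\mathsf w^{\frac{d+1}2}\Big)^{\frac2{d+1}}\|g\|_{L^2(S^{d-1})}^2,
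\]
where $\mathcal T$ ranges over tubes of length $R$ and radius $R^{1/2}$.
\end{theorem}

\section{Weighted energy and scattering for radial data}\label{srad}
In this section all functions are radial and $r=|x|$. The hypothesis of Theorem \ref{t2} is equivalent to $\frac{p-1}{p+1}<s_c<1$, and it implies $p<3$. Define
\[
d\lambda=r^{-d-1}dx\,dt,\qquad\|f\|_{Z_m(I)}=\|r^{\frac2{p-1}}f\|_{L^m(I\times\R^d,\,d\lambda)},\qquad m_*=\frac{2(p+1)}{3-p}.
\]
Then $Z_q=L^q_{t,x}$ and $\|r^2F(f)\|_{Z_{m/p}}=\|f\|_{Z_m}^p$.

\begin{lemma}\label{lrad}
Let $m\in\{p+1,2p,m_*,q\}$. Let $n=2$, or let $n=\frac{p+1}p$ and $s_c\le\frac12$. Then on any interval containing $0$,
\[
\|u\|_{Z_m}+\sup_t\|\vec u(t)\|_{\cH^{s_c}}\lesssim\|\vec u(0)\|_{\cH^{s_c}}+\|r^2\Box u\|_{Z_n}.
\]
\end{lemma}
\begin{proof}
Radial free waves satisfy
\begin{equation}\label{wstr}
\|r^{\frac d2-s}\psi\|_{L^m(d\lambda)}\lesssim\|\vec\psi(0)\|_{\cH^s},\qquad2\le m\le\infty,\qquad\frac12-\frac1m<s<\frac d2-\frac1m .
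\end{equation}
The case $m=2$ is the generalized Morawetz estimate, the case $m=\infty$ is the radial Sobolev embedding, and the rest follows by interpolation; see \cite{FW}.

The listed exponents exceed $2$ and are allowed with $s=s_c$. Indeed, $p+1<2p<m_*$ and $\frac12-\frac1{m_*}=\frac{p-1}{p+1}<s_c$. For $m=q$ the condition is $s_c>\frac1{2d}$, which holds because $\frac{p-1}{p+1}=\frac2{d+2\sigma}$. The pair $(m,s)=(n',\sigma)$ is allowed as well, since $\frac12-\frac1{p+1}<\frac14$. The dual of this last case is
\[
\Big\|\int S(-t)(0,g(t))\,dt\Big\|_{\cH^{s_c}}\lesssim\|r^2g\|_{Z_n}.
\]
As $n<m$, the Christ--Kiselev lemma \cite{CK} completes the proof.
\end{proof}

\begin{lemma}\label{lcoer}
Suppose that $\vec v(0)=0$ and $r^2\Box v\in Z_2([0,T])$. Put $\mathcal G=\|r^2(\Box v+F(v))\|_{Z_2}$. Then $\|v\|_{Z_{p+1}}^{p+1}\lesssim\mathcal G^2$. If $s_c>\frac12$, then also $\|v\|_{Z_\infty}\lesssim\mathcal G$.
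\end{lemma}
\begin{proof}
By Lemma \ref{lrad} with $m=2p$ and Fatou's lemma, we may assume that $\Box v$ is smooth and compactly supported. Let
\[
g=\Box v+F(v),\quad\psi=r^{\frac{d-1}2}v,\quad L=\partial_t+\partial_r,\quad\underline L=\partial_t-\partial_r,
\]
and let $b=\frac{(d-1)(d-3)}4$, $\alpha=\frac{(d-1)(p-1)}2$, $\kappa=2\sigma$. Then $\underline LL\psi+br^{-2}\psi+r^{-\alpha}F(\psi)=r^{\frac{d-1}2}g$. Multiplying by $2r^\kappa L\psi$ gives
\begin{multline*}
\underline L\big(r^\kappa(L\psi)^2\big)+L\Big(br^{\kappa-2}\psi^2+\frac{2r^{\kappa-\alpha}|\psi|^{p+1}}{p+1}\Big)\\
+\kappa r^{\kappa-1}(L\psi)^2+b(2-\kappa)r^{\kappa-3}\psi^2+\frac{2(\alpha-\kappa)}{p+1}r^{\kappa-\alpha-1}|\psi|^{p+1}=2r^{\kappa+\frac{d-1}2}g\,L\psi .
\end{multline*}
Here $0<\kappa<2$ and $\alpha-\kappa=(p+1)s_c-\frac{p-1}2>0$.

Integrate in $dr\,dt$ over $\{0\le t\le T,\ t-r\le c\}$. The boundary terms vanish at $t=0$ and at $r=0$, and are nonnegative at $t=T$. Use Cauchy--Schwarz to absorb $L\psi$ into the term $\kappa r^{\kappa-1}(L\psi)^2$. Taking the supremum over $c$,
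\[
\sup_c\int_{t-r=c}r^\kappa(L\psi)^2dr+\iint r^{\kappa-\alpha-1}|\psi|^{p+1}dr\,dt\lesssim\iint r^{\kappa+d}g^2\,dr\,dt .
\]
By \eqref{exps}, the last two integrals are constant multiples of $\|v\|_{Z_{p+1}}^{p+1}$ and $\mathcal G^2$.

If $s_c>\frac12$, then $\kappa<1$. Each line $t-r=c$ starts at $t=0$ or at $r=0$, where $\psi$ vanishes. So Cauchy--Schwarz gives $|\psi|\lesssim r^{\frac{1-\kappa}2}\mathcal G$, that is, $|v|\lesssim r^{-\frac2{p-1}}\mathcal G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
We have
\[
\|r^2(F(u)-F(\tilde u))\|_{Z_2}\lesssim(\|u\|_{Z_{2p}}+\|\tilde u\|_{Z_{2p}})^{p-1}\|u-\tilde u\|_{Z_{2p}} .
\]
By Lemma \ref{lrad} and the contraction principle, \eqref{nlw} is locally well-posed in $Z_{2p}$, and the solution continues as long as this norm is finite. The solution lies in $L^q_{t,x}$, so for $s_c>\frac12$ it is the solution of Theorem \ref{tloc}.

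Let $u$ exist on $[0,T]$. Let $w$ be the free wave with the same data, and let $v=u-w$. Then $|\Box v+F(v)|=|F(v)-F(v+w)|\lesssim|v|^{p-1}|w|+|w|^p$. Since $\frac{p-1}{p+1}+\frac1{m_*}=\frac12$, the two lemmas give
\[
\mathcal G\lesssim\|v\|_{Z_{p+1}}^{p-1}\|w\|_{Z_{m_*}}+\|w\|_{Z_{2p}}^p\lesssim A\,\mathcal G^{\frac{2(p-1)}{p+1}}+A^p .
\]
The power of $\mathcal G$ is less than one, and $\mathcal G<\infty$. Hence $\mathcal G\lesssim A^p+A^{\frac{p+1}{3-p}}$.

If $s_c>\frac12$, use $\|v\|_{Z_{2p}}^{2p}\le\|v\|_{Z_{p+1}}^{p+1}\|v\|_{Z_\infty}^{p-1}$ to get
\[
\|r^2F(u)\|_{Z_2}\lesssim A^p+\mathcal G^{\frac{p+1}2}.
\]
If $s_c\le\frac12$, use instead
\[
\|r^2F(u)\|_{Z_{(p+1)/p}}\lesssim A^p+\mathcal G^{\frac{2p}{p+1}}.
\]
Both right sides are $O(A+A^\Theta)$. Lemma \ref{lrad} now bounds $\|u\|_{Z_{2p}}$ and the left side of \eqref{poly} by $C(A+A^\Theta)$, uniformly in $T$. Negative times are the same. So $u$ is global and $r^2F(u)\in Z_2(\R)$, which implies scattering.
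\end{proof}

\section{Interaction Morawetz estimate}\label{smor}
We begin with a time independent inequality. Repeated indices are summed, and $\langle\cdot,\cdot\rangle$ is the $L^2(\R^d)$ pairing. Let $\Gamma=|x|^{-2}$ and $\nu=-\Delta\Gamma$. Since $d\ge4$, $\nu$ is a \emph{nonnegative} measure. It equals $2(d-4)|x|^{-4}dx$ if $d\ge5$, and a positive multiple of $\delta_0$ if $d=4$.

\begin{lemma}\label{lstat}
Let $\varrho\in C_c^\infty(\R^d)$ and $\pi\in C_c^1(\R^d)$ be nonnegative, and let $\sS_0$ be a $C_c^1$ field of symmetric positive semidefinite matrices. Put
\[
\sS=\sS_0+\pi\Id,\qquad\sT=\sS-\tfrac14(\Delta\varrho)\Id,\qquad f_i=\partial_j\sT_{ij},\qquad\mathsf m=\|f\|_{L^1}.
\]
Then $\langle\Gamma*\pi,\tr\sS\rangle+\langle\nu*\varrho,\tr\sS\rangle\lesssim\mathsf m^2$.
\end{lemma}
\begin{proof}
Let $a(z)=|z|$ and $\ell(z)=\log|z|$, and denote their derivatives by subscripts. Then $a_{ij}=\Pi_{ij}/|z|$, where $\Pi$ is the projection onto $z^\perp$. Pairing $f$ with $\nabla a(\cdot-y)$ gives the classical Morawetz identity
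\[
\int a_{ij}(x-y)\sS_{ij}(x)+\frac{(d-1)(d-3)}4\,\frac{\varrho(x)}{|x-y|^3}\,dx=-\int\nabla a(x-y)\cdot f(x)\,dx\le\mathsf m .
\]
Since $a_{ij}\sS_{ij}\ge(d-1)\pi/|z|$ and $|\nabla\Delta\ell|\lesssim|z|^{-3}$, this yields
\begin{equation}\label{one}
\|a_{ij}*\sS_{ij}\|_{L^\infty}+\|\nabla\ell*\pi\|_{L^\infty}+\|\nabla\ell*\Delta\varrho\|_{L^\infty}\lesssim\mathsf m .
\end{equation}

For symmetric matrix fields, define the symmetric bilinear form
\[
\cI(\mathsf A,\mathsf B)=\iint(a_{ij}a_{kl}-a_{ik}a_{jl})(x-y)\,\mathsf A_{ij}(x)\mathsf B_{kl}(y)\,dx\,dy .
\]
The integrand is $|x-y|^{-2}[\tr(\Pi\mathsf A)\tr(\Pi\mathsf B)-\tr(\Pi\mathsf A\Pi\mathsf B)]$. It is nonnegative when $\mathsf A$ and $\mathsf B$ are positive semidefinite. By the product rule,
\[
\partial_i(a_ja_{kl})+\partial_k(a_la_{ij})-\partial_j\partial_k(a_ia_l)=a_{ij}a_{kl}-a_{ik}a_{jl}+(a_ja_{ikl}-a_ia_{jkl}),
\]
and the last bracket is antisymmetric in $i,j$. All of these terms are locally integrable. Integrating by parts,
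\[
\cI(\sT,\sT)=-2\langle(a_ja_{kl})*\sT_{kl},f_j\rangle+\langle(a_ia_l)*f_l,f_i\rangle .
\]
Now $|\nabla a|=1$, $a_{kl}\sS_{kl}\ge0$ and $a_ja_{kk}=(d-1)\ell_j$. So \eqref{one} gives
\begin{equation}\label{ITT}
|\cI(\sT,\sT)|\lesssim\mathsf m^2 .
\end{equation}

Next, $|z|^{-2}\Pi_{ij}=\frac12(\delta_{ij}\Gamma+\ell_{ij})$ and $\Delta\ell=(d-2)\Gamma$. For a scalar function $h$, writing $\sS=\sT+\frac14(\Delta\varrho)\Id$ in the term containing $\ell_{ij}$ gives
\begin{equation}\label{Ih}
\frac{\cI(\sS,h\Id)}{d-2}=\frac12\langle\Gamma*h,\tr\sS\rangle+\frac{d-2}8\langle\Gamma*h,\Delta\varrho\rangle-\frac12\langle\nabla\ell*h,f\rangle .
\end{equation}
By \eqref{one}, the last term is $O(\mathsf m^2)$ when $h=\Delta\varrho$ or $h=\pi$.

Let $D=\langle\Gamma*\Delta\varrho,\Delta\varrho\rangle$. Then $D\ge0$, because $\widehat\Gamma\ge0$. Also $\cI(\Delta\varrho\Id,\Delta\varrho\Id)=(d-1)(d-2)D$. Expanding $\cI(\sT,\sT)$ and using \eqref{Ih} with $h=\Delta\varrho$,
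\[
\cI(\sT,\sT)=\cI(\sS,\sS)+\frac{d-2}4\langle\nu*\varrho,\tr\sS\rangle+\frac{(d-1)(d-2)-(d-2)^2}{16}D+O(\mathsf m^2).
\]
The three main terms are nonnegative, so by \eqref{ITT} each is $O(\mathsf m^2)$.

Finally, $\cI(\sS,\pi\Id)\le\cI(\sS,\sS)\lesssim\mathsf m^2$ and $|\langle\Gamma*\pi,\Delta\varrho\rangle|=\langle\nu*\varrho,\pi\rangle\lesssim\mathsf m^2$. Thus \eqref{Ih} with $h=\pi$ bounds $\langle\Gamma*\pi,\tr\sS\rangle$.
\end{proof}

\begin{proposition}\label{pmor}
Let $I=[0,T]$ and $c_p=\frac12-\frac1{p+1}$. Suppose that $v$ is $C^2$ in $t$, smooth in $x$, compactly supported in $I\times\R^d$, and solves $\Box v+F(v)=\cN$. Let $H\in C_c^1(\R^d)$ be nonnegative, with
\begin{equation}\label{Hcond}
\int_I|v\cN|\,dt\le c_p\int_I|v|^{p+1}dt+2H .
\end{equation}
Put
\[
\cE=E(v(0))+\int_I\!\int|\partial v||\cN|\,dx\,dt+\|\nabla H\|_{L^1},\qquad W=\Gamma*\int_I|v|^{p+1}dt .
\]
Then $\sup_IE(v(t))\le\cE$. For every $1$-Lipschitz function $\phi:\R^d\to I$,
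\begin{equation}\label{flux}
\int|v(\phi(x),x)|^{p+1}dx\lesssim\cE .
\end{equation}
Moreover,
\begin{equation}\label{im}
\int_I\!\int W(x)|\partial v(t,x)|^2\,dx\,dt\lesssim\cE^2 .
\end{equation}
\end{proposition}
\begin{proof}
The energy density $e$ satisfies $\partial_te-\operatorname{div}(v_t\nabla v)=v_t\cN$. Integrate over $\{0\le t\le\phi(x)\}$ and use $e+v_t\nabla v\cdot\nabla\phi\ge\frac1{p+1}|v|^{p+1}$. This proves \eqref{flux}, and constant $\phi$ gives the energy bound.

Extend $v$ outside $I$ as a free wave, with $\vec v$ continuous. Then $\|\partial v(t)\|_{L^2}^2\le2\cE$ for all $t$. Also $\sup_t\|v(t)\|_{L^2}<\infty$, since $\vec v(0),\vec v(T)\in C_c^\infty$ and $d\ge4$. The equation gives
\begin{align}
v_t^2&=|\nabla v|^2+\tfrac12\Box(v^2)+1_I(|v|^{p+1}-v\cN),\label{equi}\\
\partial_t(v_t\partial_iv)&=\partial_j(\partial_iv\,\partial_jv)+\partial_i\big[\tfrac14\Box(v^2)+1_I(c_p|v|^{p+1}-\tfrac12v\cN)\big]+1_I\,\cN\partial_iv .\label{mom}
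\end{align}
Fix $0\le\chi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$. For $R>T$ let $\chi_R(t)=\chi(t/R)$, and set
\[
\varrho=\int\chi_Rv^2dt,\qquad\sS_0=\int\chi_R\nabla v\otimes\nabla v\,dt,\qquad\pi=\int_I(c_p|v|^{p+1}-\tfrac12v\cN)\,dt+H .
\]
By \eqref{Hcond}, $\pi\ge\frac{c_p}2\int_I|v|^{p+1}dt$. Integrating \eqref{mom} against $\chi_R$ shows that, in the notation of Lemma \ref{lstat},
\[
f=-\int\chi_R'v_t\nabla v\,dt-\frac12\int\chi_R''v\nabla v\,dt-\int_I\cN\nabla v\,dt+\nabla H .
\]
Therefore $\mathsf m\lesssim\cE+o(1)$ as $R\to\infty$. Integrating \eqref{equi} against $\chi_R$,
\[
\int_I|\partial v|^2dt\le C\tr\sS-\frac12\Delta\varrho+\frac12\int\chi_R''v^2dt .
\]
Pair this with $\Gamma*\pi$, which is bounded, independent of $R$, and $\gtrsim W$. Lemma \ref{lstat} bounds the first two terms by $C\mathsf m^2$, and the third is $O(1/R)$. Letting $R\to\infty$ proves \eqref{im}.
\end{proof}

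The case $\cN=H=0$ is \eqref{imintro}.

\section{Weighted $L^2$ estimates for free waves}\label{swt}
Consider the following conditions on a measurable set $\Omega\subset\R\times\R^d$, required for all $t_0$, $x_0$, $R>0$ and both signs:
\begin{align}
|\{x:(t_0\pm|x-x_0|,x)\in\Omega\}|&\le\Phi,\label{cone}\\
|\Omega\cap(\R\times B(x_0,R))|&\le\Lambda R^2.\label{cyl}
\end{align}

\begin{proposition}\label{pwt}
Let $\psi$ be a free wave with $\|\vec\psi(0)\|_{\cH^{1/2}}\le1$.

(a) If \eqref{cone} holds and $|m(\xi)|\lesssim\min(1,|\xi|)$, then $\|m(D)\psi\|_{L^2(\Omega)}\lesssim\Phi^{\frac1{d+1}}$.

(b) If \eqref{cone} and \eqref{cyl} hold and $0<\theta<1$, then $\|\psi\|_{L^2(\Omega)}\lesssim_\theta\Phi^{\frac\theta d}(\Lambda\Phi)^{\frac{1-\theta}{2d-1}}$.
\end{proposition}
\begin{proof}
We first work at frequency one. Let $Uh=e^{\pm it|\nabla|}\beta(D)h$, where $\beta$ is a radial Littlewood--Paley cutoff supported in $\frac12\le|\xi|\le2$. Then $UU^*$ is convolution in $z=(t,x)$ with a kernel $K$, and by stationary phase
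\[
|K(z)|\lesssim\langle z\rangle^{-\frac{d-1}2}\langle|t|-|x|\rangle^{-2}.
\]
Take a smooth dyadic partition of unity $\{\zeta_R\}_{R\ge1}$, with $\zeta_R$ supported where $\langle z\rangle\sim R$. Let $A_Rg=1_\Omega\big((\zeta_RK)*(1_\Omega g)\big)$, so that $\|1_\Omega U\|^2\le\sum_R\|A_R\|$. All operator norms are between $L^2$ spaces. We claim that
\begin{equation}\label{three}
\|A_R\|\lesssim R,\qquad\|A_R\|\lesssim R^{-\frac{d-1}2}\Phi,\qquad\|A_R\|\lesssim_\epsilon R^\epsilon(\Lambda R^{\frac32})^{\frac2{d+1}},
\end{equation}
where only the third bound uses \eqref{cyl}.

The second bound is Schur's test. Indeed, \eqref{cone} shows that $\int_\Omega\langle|t-t_0|-|x-x_0|\rangle^{-2}dx\,dt\lesssim\Phi$ for every $(t_0,x_0)$.

For the other two, tile $\R^{1+d}$ by cubes $Q$ of side $R$. The operator $1_QA_R1_{Q'}$ vanishes unless $Q$ and $Q'$ are within distance $O(R)$. Since $\|\widehat{\zeta_R}\|_{L^1}\lesssim1$, it is a bounded superposition of conjugates of $1_{\Omega\cap Q}UU^*1_{\Omega\cap Q'}$ by modulations. Hence
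\[
\|A_R\|\lesssim\sup_Q\|1_{\Omega\cap Q}U\|^2 .
\]
The first bound now follows from $\|Uh(t)\|_{L^2}\lesssim\|h\|_{L^2}$.

For the third, let $\mathsf w(x)=\min(1,|\{t:(t,x)\in\Omega\}|)$. For fixed $x$, the function $Uh(\cdot,x)$ has frequencies in $[-2,2]$. By Bernstein's inequality and Plancherel's theorem in $t$,
\[
\int1_\Omega|Uh|^2dt\lesssim\mathsf w(x)\int|Uh|^2dt\lesssim\mathsf w(x)\int_{1/2}^2\Big|\int_{S^{d-1}}e^{i\tau x\cdot\omega}\hat h(\tau\omega)\,d\omega\Big|^2d\tau .
\]
A tube of length $R$ and radius $R^{1/2}$ is covered by $O(R^{1/2})$ balls of radius $R^{1/2}$. By \eqref{cyl} and $\mathsf w\le1$, the integral of $\mathsf w^{(d+1)/2}$ over such a tube is $O(\Lambda R^{3/2})$. Applying Theorem \ref{tciw} for each $\tau$ proves the third bound.

The first two bounds in \eqref{three} sum to
\begin{equation}\label{unit1}
\|1_\Omega U\|^2\lesssim\Phi^{\frac2{d+1}} .
\end{equation}
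The geometric mean of all three, with exponents $\frac{d-4}{2d-1}$, $\frac2{2d-1}$, $\frac{d+1}{2d-1}$, is at most $R^\epsilon(\Lambda\Phi)^{\frac2{2d-1}}$. Taking $\epsilon$ small in terms of $\theta$, we get
\[
\|A_R\|\lesssim_\theta(\Lambda\Phi)^{\frac{2(1-\theta)}{2d-1}}\big[R^{\frac1{2d}}\min(R,R^{-\frac{d-1}2}\Phi)\big]^\theta .
\]
Summing over $R\ge1$,
\begin{equation}\label{unit2}
\|1_\Omega U\|^2\lesssim_\theta(\Lambda\Phi)^{\frac{2(1-\theta)}{2d-1}}\min(\Phi,\Phi^\gamma)^\theta,\qquad\gamma=\frac{2d+1}{d(d+1)}<\frac2d .
\end{equation}

Now let $\kappa_M$ be the norm of the map $\vec\psi(0)\mapsto\beta(D/M)\psi$ from $\cH^{1/2}$ to $L^2(\Omega)$. Rescaling to frequency one replaces $\Phi,\Lambda$ by $M^d\Phi,M^{d-1}\Lambda$, and produces a factor $M^{-2}$ in $\kappa_M^2$. So \eqref{unit1} gives $\kappa_M\lesssim(\Phi/M)^{\frac1{d+1}}$. Summing $\min(1,M)\kappa_M$ over dyadic $M$ proves (a). Similarly, \eqref{unit2} gives
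\[
\kappa_M^2\lesssim_\theta(\Lambda\Phi)^{\frac{2(1-\theta)}{2d-1}}\big[M^{-2}\min(M^d\Phi,(M^d\Phi)^\gamma)\big]^\theta .
\]
The bracket equals $\Phi^{2/d}$ at $M=\Phi^{-1/d}$ and decays geometrically on both sides. This proves (b).
\end{proof}

\section{Global well-posedness when $s_c>\frac34$}\label{sgwp}
From now on $0<\sigma<\frac14$ and $s=s_c-\frac12$. Fix an even, nonnegative $\varphi\in C_c^\infty(B(0,\frac12))$ with integral one, and put
\[
\sP h=\varphi*h,\qquad v=\sP u,\qquad w=u-v,\qquad V=|v|^{p-1}.
\]
Let $\delta_yh=h(\cdot+y)-h$ and $d\mu=1_{|y|\le1}|y|^{-d-2s}dy$. By Plancherel's theorem,
\begin{equation}\label{star}
\|\vec h\|_*^2:=\int\|\delta_y\vec h\|_{\cH^{1/2}}^2\,d\mu(y)\sim\|\min(|\nabla|,|\nabla|^s)\vec h\|_{\cH^{1/2}}^2 .
\end{equation}
In this section $\|\cdot\|_r$ is the norm of $L^r(I\times\R^d)$, and $c$ denotes positive constants depending on $d$ and $p$.

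\begin{proposition}\label{pmain}
There is $\eta_0=\eta_0(d,p)>0$ with the following property. Suppose that $u$ solves \eqref{nlw} on $I=[0,T]$ with compactly supported data, and that
\[
\eta:=E(v(0))^{1/2}+\|\vec u(0)\|_*\le\eta_0 .
\]
Let $Y=(\int\|\delta_yu\|_\cV^2\,d\mu)^{1/2}$. Then, uniformly in $T$ and in the size of the support,
\[
\sup_IE(v(t))^{1/2}+\|v\|_\infty+\|w\|_q+Y\lesssim\eta .
\]
\end{proposition}
\begin{proof}
\emph{Step 1: the bootstrap.} The function $u$ has compact support, so $u\in L^{q_0}(I\times\R^d)$. Also $|\Box\delta_yu|\lesssim(|u|+|u(\cdot+y)|)^{p-1}|\delta_yu|$. Split $I$ into intervals on which $\|u\|_q$ is small, and use \eqref{exps}, \eqref{str} and Lemma \ref{ltrans}. This gives $\|\delta_yu\|_\cV\le C(u,I)\|\delta_y\vec u(0)\|_{\cH^{1/2}}$, so $Y<\infty$.

Each of $\nabla v$, $|\nabla|^s\nabla v$, $w$, $|\nabla|^sw$ is obtained from $u$ by a multiplier that is $O(\min(|\xi|,|\xi|^s))$. By \eqref{star}, each has $\cV$ norm $O(Y)$. So \eqref{str} and Lemma \ref{ltrans}(a) give
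\begin{equation}\label{X}
X:=\|\partial v\|_{q_0}+\|\partial v\|_q+\|w\|_{q_0}+\|w\|_q\lesssim Y .
\end{equation}
For $|y|\le1$ and $q_0\le r\le q$ we also have $\|\delta_yu\|_r\le\|\nabla v\|_r+2\|w\|_r\lesssim X$.

The function $v$ solves $\Box v+F(v)=\cN$, where $\cN=F(v)-\sP F(u)$. Since $\dot H^{s_c}\subset L^{d(p-1)/2}$ and $d(p-1)/2\ge p$, we have $F(u)\in C(I;L^1)$. Thus $v$ has the regularity required in Proposition \ref{pmor}. Let $g_y=u(\cdot+y)-v=\delta_yu+w$. Then
\begin{equation}\label{N}
|\cN|\le\int\varphi(y)|F(v)-F(v+g_y)|\,dy\lesssim\int\varphi(y)\big(V|g_y|+|g_y|^p\big)\,dy .
\end{equation}
By Young's inequality, $|v\cN|\le c_p|v|^{p+1}+C\int\varphi(y)|g_y|^{p+1}dy$. By Jensen's inequality, \eqref{Hcond} therefore holds with
\[
H(x)=C\int_I\iint\varphi(x-y)\varphi(x-y')|u(t,y)-u(t,y')|^{p+1}dy\,dy'\,dt .
\]
This function satisfies $\|\nabla H\|_{L^1}\lesssim\sup_{|y|\le1}\|\delta_yu\|_{p+1}^{p+1}\lesssim X^{p+1}$. Define $\cE$ and $W$ as in Proposition \ref{pmor}. From $v=\sP v+\sP w$ and Sobolev embedding,
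\begin{equation}\label{Linf}
\|v\|_\infty\lesssim\cE^{1/2}+Y .
\end{equation}

The quantity $\cE^{1/2}+\|v\|_\infty+X$ is continuous in $T$, and it is $O(\eta)$ at $T=0$. By \eqref{X} and \eqref{Linf}, it suffices to prove the following for a small fixed $\varepsilon>0$: if
\begin{equation}\label{boot}
\cE^{1/2}+\|v\|_\infty+X\le\varepsilon,
\end{equation}
then $\cE^{1/2}+Y\lesssim\eta$. Assume \eqref{boot} from now on.

\medskip
\emph{Step 2: linear estimates with the weight $V$.} For $k\ge0$ let
\[
\Sigma_k=\{(t,x)\in I\times\R^d:W(x)\le2^kV(t,x)\}.
\]
These sets increase, and they cover $\{V>0\}$. We claim that for every $\psi\in\cV$,
\begin{align}
\|V^{1/2}m(D)\psi\|_2&\lesssim\varepsilon^c\|\psi\|_\cV\qquad\text{if }|m(\xi)|\lesssim\min(1,|\xi|),\label{K1}\\
\|V^{1/2}\psi\|_{L^2(\Sigma_k)}+\|V^{1/2}|\nabla|^{-1}\psi_t\|_{L^2(\Sigma_k)}&\lesssim\varepsilon^c\,2^{\frac k{2d-1}}\|\psi\|_\cV .\label{K2}
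\end{align}

For dyadic $\rho$ let $\Omega_\rho=\{\rho^{-2}<V\le4\rho^{-2}\}\subset I\times\R^d$. This set is empty unless $\rho>\varepsilon^{-(p-1)/2}$. By \eqref{exps}, $|v|^{p+1}\sim\rho^{-d-2\sigma}$ on $\Omega_\rho$. Apply \eqref{flux} to cones, truncated at $t=0$ and $t=T$. It shows that $\Omega_\rho$ satisfies \eqref{cone} with
\[
\Phi=C\rho^{d+2\sigma}.
\]
Next suppose that $\R\times B(x_0,R)$ meets $\Omega_\rho\cap\Sigma_k$ at a point $(t_1,x_1)$. Then
\[
\int_I\int_{B(x_0,R)}|v|^{p+1}dx\,dt\le4R^2W(x_1)\lesssim2^k\rho^{-2}R^2 .
\]
So $\Omega_\rho\cap\Sigma_k$ satisfies \eqref{cyl} with $\Lambda=C2^k\rho^{d-2+2\sigma}$, and
\begin{equation}\label{gain}
\Lambda\Phi\sim2^k\rho^{2d-1}\rho^{-(1-4\sigma)} .
\end{equation}
Since $\sigma<\frac14$, Proposition \ref{pwt} with $\theta$ small gives, for free waves of unit norm,
\begin{equation}\label{free}
\|m(D)\psi\|_{L^2(\Omega_\rho)}\lesssim\rho^{1-c},\qquad\|\psi\|_{L^2(\Omega_\rho\cap\Sigma_k)}\lesssim2^{\frac k{2d-1}}\rho^{1-c},
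\end{equation}
for some $0<c<1$.

To pass to $\cV$ we need a crude bound on $|\Omega_\rho|$. Let $\varphi_l=l^{-d}\varphi(\cdot/l)$. By \eqref{boot}, $\|\varphi_l*v\|_\infty\lesssim l^{-(d-2)/2}$ and $\|v-\varphi_l*v\|_{q_0}\lesssim l$. Choose $l$ to be a large multiple of $\rho^{4/((p-1)(d-2))}$. Then $|v-\varphi_l*v|\ge\frac12\rho^{-2/(p-1)}$ on $\Omega_\rho$, and Chebyshev's inequality gives $|\Omega_\rho|\lesssim\rho^C$.

Interpolating with \eqref{str}, the bounds \eqref{free} hold with $L^r$ in place of $L^2$ for $2<r<q_0$. By Lemma \ref{ltrans}(a), the $L^r$ bounds extend to the unit ball of $\cV$, and to $|\nabla|^{-1}\psi_t$. Returning to $L^2$ by H\"older's inequality costs $|\Omega_\rho|^{\frac12-\frac1r}$, which is $O(\rho^{c/2})$ if $r$ is close to $2$. Multiplying by $V^{1/2}\le2/\rho$ and summing over $\rho>\varepsilon^{-(p-1)/2}$ proves \eqref{K1} and \eqref{K2}.

\medskip
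\emph{Step 3: weighted bounds for the solution.} Let $\Sigma_0'=\Sigma_0$ and $\Sigma_k'=\Sigma_k\setminus\Sigma_{k-1}$. On $\Sigma_0'$ use \eqref{K2} with $\psi=|\nabla|v$ and $\psi=\nabla v$. Outside $\Sigma_{k-1}$ we have $V<2^{1-k}W$, and we use \eqref{im}. This gives
\begin{equation}\label{level}
\|V^{1/2}\partial v\|_{L^2(\Sigma_k')}\lesssim2^{-k/2}(\varepsilon^cY+\cE),\qquad k\ge0 .
\end{equation}
In particular $Q:=\|V^{1/2}\partial v\|_2\lesssim\varepsilon^cY+\cE$.

For $|y'|\le1$ we have $V^{1/2}\lesssim V^{1/2}(\cdot+y')+|\delta_{y'}v|^{(p-1)/2}$. So for $|y|\le1$,
\[
\|V^{1/2}\delta_yv\|_2\le|y|\sup_{|y'|\le1}\|V^{1/2}\nabla v(\cdot+y')\|_2\lesssim|y|\big(Q+\|\nabla v\|_{p+1}^{\frac{p+1}2}\big)\lesssim|y|(\varepsilon^cY+\cE).
\]
Write $\delta_yu=\delta_yv+(1-\sP)\delta_yu$ and apply \eqref{K1} to the second term. Since $\int|y|^2d\mu<\infty$,
\begin{equation}\label{Q1}
Q_1:=\Big(\int\|V^{1/2}\delta_yu\|_2^2\,d\mu\Big)^{1/2}\lesssim\varepsilon^cY+\cE .
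\end{equation}
Because $w=-\int\varphi(y)\delta_yu\,dy$, we also have
\begin{equation}\label{Qw}
\|V^{1/2}w\|_2+\int\varphi(y)\|V^{1/2}g_y\|_2\,dy\lesssim Q_1 .
\end{equation}

\medskip
\emph{Step 4: the bound on $Y$.} We use the equations
\[
\Box\nabla v=-p\,\sP(V\nabla v)-\nabla\sP\big(F(u)-F(v)\big),\qquad\Box\delta_yw=-(1-\sP)\delta_yF(u),
\]
together with
\[
|F(u)-F(v)|\lesssim V|w|+|w|^p,\qquad|\delta_yF(u)|\lesssim\big(V+|w|^{p-1}+|\delta_yu|^{p-1}\big)|\delta_yu| .
\]
Split each forcing term according to these bounds, and apply Lemma \ref{ltrans}(b) to each piece. The term $V\nabla v$ is divided among the sets $\Sigma_k'$ and handled with \eqref{K2}. The other terms containing $V$ are handled with \eqref{K1}, which applies to the multipliers $\nabla\sP$ and $1-\sP$. The terms without $V$ are placed in $L^{q_0'}$ by \eqref{exps}. The result is
\begin{align*}
\|\nabla v\|_\cV&\lesssim\eta+\varepsilon^c\sum_{k\ge0}2^{\frac k{2d-1}}\|V^{1/2}\nabla v\|_{L^2(\Sigma_k')}+\varepsilon^c\|V^{1/2}w\|_2+\varepsilon^{p-1}\|w\|_{q_0},\\
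\|\delta_yw\|_\cV&\lesssim\|\delta_y\vec u(0)\|_{\cH^{1/2}}+\varepsilon^c\|V^{1/2}\delta_yu\|_2+\varepsilon^{p-1}\|\delta_yu\|_\cV .
\end{align*}
The series converges by \eqref{level}. Now use $\|\delta_yu\|_\cV\lesssim|y|\|\nabla v\|_\cV+\|\delta_yw\|_\cV$ and take the $L^2(d\mu)$ norm. With \eqref{Q1} and \eqref{Qw}, this gives $Y\lesssim\eta+\varepsilon^cY+\cE$. Since $Y<\infty$, for small $\varepsilon$ we obtain
\begin{equation}\label{Y}
Y\lesssim\eta+\cE .
\end{equation}

\medskip
\emph{Step 5: the bound on $\cE$.} By \eqref{N}, \eqref{Qw} and H\"older's inequality,
\[
\int_I\!\int|\partial v||\cN|\,dx\,dt\lesssim QQ_1+\|\partial v\|_{p+1}\sup_{|y|\le1}\|g_y\|_{p+1}^p\lesssim QQ_1+X^{p+1}.
\]
Also $\|\nabla H\|_{L^1}\lesssim X^{p+1}\lesssim\varepsilon^{p-1}Y^2$. By Step 3 and \eqref{Y},
\[
\cE\lesssim\eta^2+\varepsilon^cY^2+\cE^2\lesssim\eta^2+\cE^2 .
\]
Since $\cE\le\varepsilon^2$, we conclude that $\cE\lesssim\eta^2$, and then that $Y\lesssim\eta$.
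\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
By time reversal we may consider only $t\ge0$. We have $\dot H^{d/(d+2\sigma)}\subset L^{p+1}$ and $s_c<\frac d{d+2\sigma}<1$. So the quantity $\eta$ of Proposition \ref{pmain} is a continuous function of $\vec u(0)\in\cH^{s_c}$. It is controlled by powers of finitely many norms $\|m(D)\vec u(0)\|_{\cH^{s_c}}$, where $m$ is bounded and tends to $0$ at the origin. The scaling \eqref{scal} replaces $m(D)$ by $m(\lambda D)$ in these norms, so they tend to $0$ as $\lambda\to0$ by dominated convergence. We may therefore assume that $\eta<\eta_0$.

Let $\chi\in C_c^\infty(\R^d)$ equal $1$ on the unit ball, and let $u^n$ be the solution with data $\chi(x/n)\vec u(0)$. These data converge to $\vec u(0)$ in $\cH^{s_c}$, so Proposition \ref{pmain} applies to $u^n$ for large $n$. It bounds $\sP u^n(t)$ in $L^{p+1}\cap L^\infty\subset L^q$, and it bounds $(1-\sP)u^n$ in $L^q_{t,x}$. Hence
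\begin{equation}\label{Lq}
\|u^n\|_{L^q_{t,x}([0,T]\times\R^d)}\lesssim(1+T)^{1/q}
\end{equation}
throughout the lifespan of $u^n$. By Theorem \ref{tloc}, $u^n$ exists for all $t\ge0$. By finite speed of propagation, $u=u^n$ on $\{|x|+t<n\}$ as long as $u$ exists. So $u$ satisfies \eqref{Lq} and is global. Uniqueness and continuous dependence follow from Theorem \ref{tloc}.

Proposition \ref{pmain} also bounds $\sP\vec u^n(t)$ in $\cH^1$, bounds $(1-\sP)\vec u^n(t)$ in $\cH^{s_c}$, and bounds the $2$-variation of $S(-t)\vec u^n(t)$ in the norm $\|\cdot\|_*$. These bounds are uniform in $n$ and $t$, and they pass to $u$ by weak lower semicontinuity. Thus $S(-t)\vec u(t)$ is bounded in $\cH^{s_c}+\cH^1$. Having finite $2$-variation, it converges in $\|\cdot\|_*$ as $t\to\infty$, and its limit $\vec u_+$ lies in $\cH^{s_c}+\cH^1$. Finally, \eqref{star} gives $\|P_{>N}\vec h\|_{\cH^{s_c}}\lesssim_N\|\vec h\|_*$, which proves \eqref{hiscat}.
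\end{proof}

\begin{remark}
The hypothesis $s_c>\frac34$ is used only to make the exponent $1-4\sigma$ in \eqref{gain} positive. The rest of this section needs only $\frac12<s_c<1$.
\end{remark}

\end{document}
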